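\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\gap}{gap}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Retracting a Graph Onto Its Terminals:\\ A Nearly Tight Gap for $0$-Extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic step in graph partitioning and graph compression is to send every vertex to one of $k$ terminals, so that adjacent vertices are sent to nearby terminals. It has been known since 2003 that this can be done at a loss of $O(\log k/\log\log k)$, and it has remained open whether a loss close to $\log k$ is necessary. We show that it is, in each of the following settings.
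\begin{itemize}
\item The metric relaxation of the $0$-Extension problem has integrality gap $\Omega(\log k/(\log\log k)^5)$. The previous lower bound, due to Schwartz and Tur, was $\Omega(\log^{2/3}k)$.
\item There are networks with $k$ terminals for which every contraction-based flow sparsifier has quality $\Omega(\log k/(\log\log k)^5)$.
\item There are metric spaces in which every random retraction onto a certain $k$-point subset stretches some pair by $\Omega(\log k/(\log\log k)^5)$ in expectation.
\end{itemize}
All three bounds are optimal up to a power of $\log\log k$. They come from one sparse random graph on a product set, whose coordinates can be used to cut all of its sufficiently small subgraphs. This resembles the design by which Moshkovitz and Shapira obtained graphs without expanding subgraphs.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many algorithms for graphs with terminals first solve a linear program that places all the vertices in a metric space, and then move each vertex to a terminal. The loss incurred in the second step governs the approximation of labeling problems~\cite{CKR,FHRT} and the quality of vertex sparsifiers~\cite{Moitra,LM,CLLM,MM,EGKRTT}. It is also closely tied to the extension of Lipschitz functions~\cite{LN}. The problem that isolates this step was introduced by Karzanov~\cite{Karzanov}.

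\begin{definition}[$0$-Extension]
An instance consists of a graph on a vertex set $U$ with capacities $c_{xy}\ge0$, a set $T\subseteq U$ of $k$ \emph{terminals}, and a metric $D$ on $T$. A \emph{retraction} is a map $f:U\to T$ that fixes every terminal. The goal is to minimize
$$\cost(f)=\sum_{xy}c_{xy}\,D(f(x),f(y))\;.$$
The \emph{metric relaxation} minimizes $\sum_{xy}c_{xy}\,\delta(x,y)$ over all semimetrics $\delta$ on $U$ that agree with $D$ on $T$. We write $\gap(k)$ for the supremum, over all instances with $k$ terminals, of the ratio between the two optima.
\end{definition}

C\u{a}linescu, Karloff and Rabani~\cite{CKR} proved that $\gap(k)$ lies between $\Omega(\sqrt{\log k})$ and $O(\log k)$. Fakcharoenphol, Harrelson, Rao and Talwar~\cite{FHRT} lowered the upper bound to $O(\log k/\log\log k)$. The lower bound stood for two decades, until Schwartz and Tur~\cite{ST} raised it to $\Omega(\log^{2/3}k)$. To our knowledge these are still the best bounds. We determine the correct power of $\log k$, by proving that
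$$\gap(k)=\Omega\left(\frac{\log k}{(\log\log k)^5}\right).$$
A factor of $(\log\log k)^4$ between the two bounds remains open.

Our construction has a parallel in the work of Moshkovitz and Shapira~\cite{MS} on expander decompositions. By randomly sparsifying the hypercube, they obtained a graph that is hard to break into small pieces even though none of its subgraphs expands well. The sparse cut in a large subgraph is supplied by a coordinate of the cube. We use such hereditary non-expansion as an obstruction to retractions: if an expander is mapped into a graph all of whose subgraphs are easy to cut, then it is either stretched or collapsed. We do not apply the theorem of~\cite{MS} itself, since our graph has to contain expanders as well. Instead we build a sparse random graph on a product of a few large sets. The $i$-th coordinate supplies cuts for all subgraphs below a certain size, and the expander at the next level is just below that size.

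Logarithms are to base $2$, and $k$ is always sufficiently large. We fix the parameters
\begin{gather*}
r=\lceil\log\log k\rceil,\qquad g=\left\lfloor\frac{\log k}{50r^3}\right\rfloor,\qquad \Delta=2^{4r},\qquad K=100r,\qquad Q=2^{25rg},\\
N_i=Q^{2r-i}\quad\text{and}\quad w_i=K^{i-1}\qquad(1\le i\le r)\;.
\end{gather*}
Note that $r\le g\le 2^r$. Put $V=[N_1]\times\cdots\times[N_r]$ and $n=|V|$, so that $n\le Q^{2r^2}\le k$. An \emph{$\ell$-block} is a subset of $V$ obtained by fixing the coordinates $\ell+1,\ldots,r$. Thus the $0$-blocks are singletons, and $V$ is the only $r$-block.

Graphs may have loops and parallel edges, and a loop adds $2$ to the degree. A regular graph is a \emph{$\lambda$-expander} if its normalized adjacency matrix has operator norm at most $\lambda$ on the functions of mean zero. The following theorem describes our graph. In it, and throughout, $d$ is the shortest-path metric of $G$, and diameters refer to $d$ unless stated otherwise.

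\begin{theo}\label{theo:main}
There is a graph $G=G_k$ on $V$ with edge set $E_1\cup\cdots\cup E_r$, where every edge of $E_\ell$ has length $w_\ell$ and lies inside an $\ell$-block, such that the following hold.
\begin{enumerate}
\item On every $\ell$-block, $E_\ell$ forms a $2\Delta$-regular $2^{-r}$-expander. It joins each $(\ell-1)$-block to at most $2\Delta$ of the $(\ell-1)$-blocks.
\item Every ball of radius $2gw_r$ contains at most $n/4$ vertices.
\item Let $1\le i\le r$, and let $H$ be any subgraph of $G$ with at most $N_i/\sqrt Q$ vertices. There is a random partition of $V(H)$ into parts of diameter at most $4gw_i$, in which every edge of $H$ of length $w$ is cut with probability at most $3w/(gw_i)$.
\end{enumerate}
\end{theo}

Item (iii) is the heart of the theorem. In a general graph on $t$ vertices, a partition of this kind loses a factor of $\log t$ in the cutting probability, whereas here the loss is constant. The size restriction is necessary, and $N_i/\sqrt Q=N_i^{1-o(1)}$ is essentially the right threshold. Indeed, take $i=1$ and let $H$ be a $1$-block with its edges from $E_1$. It has $N_1$ vertices, while a set of diameter $4g$ has at most $(2r\Delta+1)^{4g}=o(N_1)$ vertices. By item (i), every partition of $H$ into such sets cuts almost all of its edges.

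\subsection{Collapsing maps}

Our applications use Theorem~\ref{theo:main} through a statement about maps from $G$ to itself. Put
$$\tau=\frac{g}{100K}=\Theta\left(\frac{\log k}{(\log\log k)^4}\right).$$
Given $F:V\to V$, call an edge $xy\in E_1$ \emph{stretched} if $F(x)\ne F(y)$. For $\ell\ge2$, call an edge $xy\in E_\ell$ \emph{stretched} if $d(F(x),F(y))>\tau w_\ell$. Let $b_\ell$ be the fraction of the edges of $E_\ell$ that are stretched.

\begin{theo}\label{theo:collapse}
Let $G$ be the graph of Theorem~\ref{theo:main}, and let $F:V\to V$ satisfy $b_1+\cdots+b_r\le1/40$. Then $F$ maps some $n/2$ or more vertices into a set of diameter at most $gw_r$. Consequently, at least $n/4$ vertices $x$ satisfy $d(x,F(x))>gw_r$.
\end{theo}

In words, a map that contracts most of the shortest edges must either stretch many longer edges by a factor of nearly $\log k$, or collapse the whole graph.

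\subsection{Paper overview}

Section~\ref{sec:app} derives the three lower bounds from Theorem~\ref{theo:collapse}. Theorems~\ref{theo:main} and~\ref{theo:collapse} are proved in Sections~\ref{sec:main} and~\ref{sec:collapse}, with two lemmas postponed to Section~\ref{sec:missing}. Section~\ref{sec:conc} lists some open problems.

To prove Theorem~\ref{theo:main}, we let the edges of $E_\ell$ act on the first $\ell$ coordinates by independent random permutations. Seen through the $i$-th coordinate, the edges of $E_i,\ldots,E_r$ form a random regular graph on $N_i$ vertices. Small subgraphs of that graph are so sparse that deleting each edge with probability about $1/g$ leaves at most one cycle per component. We pull this deletion back to $G$.

Theorem~\ref{theo:collapse} is proved one level at a time. Suppose that $F$ collapses the $i$-blocks. The image of an $(i+1)$-block is then described by only $N_{i+1}=N_i/Q$ points, so item (iii) applies to the paths between them. The resulting partition cuts few edges of the $(i+1)$-block. That block is an expander, so one part must be large, and the block is collapsed as well.

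Several ingredients come from earlier work. Attaching a pendant terminal to each vertex is the scheme of~\cite{CKR}. Randomly twisting one expander over another, with different edge lengths on the two levels, is the idea of~\cite{ST}, whose analysis of two levels is topological. The tree-like structure of small subgraphs of random graphs was exploited by Arora et al.~\cite{ALNRRV}, and Mendel and Naor~\cite{MN} used it to study maps of expanders into random graphs. What is new here is the use of shrinking levels, which makes the collapse a consequence of hereditary non-expansion, together with a way of propagating the collapse through $\log\log k$ levels with only additive losses.

\section{Applications of Main Results}\label{sec:app}

\subsection{The integrality gap of the metric relaxation}

We first recall the upper bound that we wish to match.

\begin{theo}[\cite{FHRT}]\label{theo:FHRT}
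$\gap(k)=O(\log k/\log\log k)$.
\end{theo}

Form a graph $G^+$ by attaching $k$ new leaves to $G$ by edges of length $\tau$, at least one leaf to each vertex. The leaves are the terminals, and $D$ is the shortest-path metric of $G^+$ restricted to them. For every $x\in V$ choose one leaf $t_x$ attached to $x$. Give the edge $xt_x$ capacity $1/(n\tau)$, give every edge of $E_\ell$ capacity $1/(\Delta nw_\ell)$, and give the remaining edges capacity $0$. Write $\ell(e)$ for the length of an edge $e$. Since $|E_\ell|=\Delta n$, we have
\begin{equation}\label{eq:volume}
\sum_e c_e\,\ell(e)=r+1\;.
\end{equation}

\begin{claim}\label{claim:cost}
Every retraction $f$ of $G^+$ has $\cost(f)\ge\tau/40$.
\end{claim}
\begin{proof}
For $x\in V$, let $F(x)$ be the vertex to which the terminal $f(x)$ is attached. If $F(x)\ne F(y)$ then $D(f(x),f(y))=d(F(x),F(y))+2\tau$. As $w_1=1$, every stretched edge $xy\in E_\ell$ satisfies $D(f(x),f(y))>\tau w_\ell$, also when $\ell=1$. Hence $\cost(f)\ge\tau(b_1+\cdots+b_r)$, and we are done if this sum exceeds $1/40$.

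Otherwise Theorem~\ref{theo:collapse} gives $n/4$ vertices $x$ with $D(t_x,f(x))\ge d(x,F(x))>gw_r$. Their pendant edges contribute at least $gw_r/(4\tau)$ to the cost. This is at least $\tau/4$, because $w_r\ge2^r\ge g\ge\tau$.
\end{proof}

\begin{coro}\label{coro:gap}
$\gap(k)=\Omega(\log k/(\log\log k)^5)$.
\end{coro}
\begin{proof}
The shortest-path metric of $G^+$ is feasible for the relaxation, and by~(\ref{eq:volume}) its value is at most $r+1$. Claim~\ref{claim:cost} therefore gives $\gap(k)\ge\tau/(40(r+1))$.
\end{proof}

\subsection{Contraction-based flow sparsifiers}

Vertex sparsifiers, introduced by Moitra~\cite{Moitra} and by Leighton and Moitra~\cite{LM}, replace a network by a network on its terminals alone. The standard construction uses contractions. For a retraction $f$ and distinct terminals $s,t$, let $c_f(s,t)$ be the total capacity of the edges whose ends are mapped to $\{s,t\}$. A \emph{contraction-based sparsifier} is a network on $T$ with capacities $\E[c_f(s,t)]$, where $f$ is a random retraction.

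Every multicommodity demand between terminals that can be routed in the original network can be routed in such a sparsifier. The \emph{quality} of the sparsifier is the least $\alpha$ such that, conversely, every demand routable in it can be routed in the original network with congestion $\alpha$.

\begin{theo}[\cite{LM}; see also \cite{CLLM,EGKRTT}]
Every network with $k$ terminals has a contraction-based sparsifier of quality $O(\log k/\log\log k)$.
\end{theo}

This guarantee can be improved by at most a power of $\log\log k$.

\begin{coro}
Every contraction-based sparsifier of $G^+$ has quality $\Omega(\log k/(\log\log k)^5)$.
\end{coro}
\begin{proof}
The demand $\E[c_f(s,t)]$ is routable in the sparsifier. Suppose that it is routed in $G^+$ with congestion $\alpha$. Every path from $s$ to $t$ has length at least $D(s,t)$. By~(\ref{eq:volume}) and Claim~\ref{claim:cost},
$$\alpha(r+1)\ge\sum_{\{s,t\}}\E[c_f(s,t)]\,D(s,t)=\E[\cost(f)]\ge\tau/40\;.\qedhere$$
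\end{proof}

\subsection{Random retractions of metric spaces}

Let $(U,\rho)$ be a finite metric space and let $T\subseteq U$ have $k$ points. By Theorem~\ref{theo:FHRT} and the minimax theorem, there is a random retraction $f:U\to T$ such that
\begin{equation}\label{eq:retract}
\E[\rho(f(x),f(y))]\le\alpha\,\rho(x,y)\qquad\text{for all }x,y\in U,
\end{equation}
with $\alpha=O(\log k/\log\log k)$. Averaging over $f$ extends any Lipschitz map from $T$ to a Banach space at a loss of $\alpha$, which is the bound of Lee and Naor~\cite{LN}. The next corollary shows that random retractions cannot give a substantially better extension theorem.

\begin{coro}
There is a metric space on at most $2k$ points, with a subset $T$ of $k$ points, for which~(\ref{eq:retract}) forces $\alpha=\Omega(\log k/(\log\log k)^5)$.
\end{coro}
\begin{proof}
Take the shortest-path metric of $G^+$. Summing~(\ref{eq:retract}) over the edges, weighted by their capacities, gives $\tau/40\le\E[\cost(f)]\le\alpha(r+1)$.
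\end{proof}

\section{Proof of Theorem~\ref{theo:main}}\label{sec:main}

We first define $G$ and establish two properties that it has with high probability. We then show how to cut very sparse graphs, and finally deduce the three items of the theorem.

\subsection{Construction}

For all $1\le i\le\ell\le r$ and $a\in[\Delta]$, choose a uniformly random permutation $\sigma^{i}_{\ell,a}$ of $[N_i]$, all choices being independent. Define a permutation of $V$ by
$$\sigma_{\ell,a}(x_1,\ldots,x_r)=\big(\sigma^1_{\ell,a}(x_1),\ldots,\sigma^\ell_{\ell,a}(x_\ell),\,x_{\ell+1},\ldots,x_r\big)\;.$$
For every $x\in V$ and $a\in[\Delta]$, the set $E_\ell$ has an edge with \emph{tail} $x$, \emph{head} $\sigma_{\ell,a}(x)$ and \emph{label} $(\ell,a)$. Edges may be traversed in both directions.

Let $Y_i$ be the graph on $[N_i]$ defined in the same way by the permutations $\sigma^i_{\ell,a}$ with $\ell\ge i$ and $a\in[\Delta]$. It records how $G$ acts on the $i$-th coordinate.

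\begin{lemma}\label{lemma:random}
With probability $1-o(1)$, both of the following hold.
\begin{enumerate}
\item[(a)] For every $\ell$, the edges of $E_\ell$ form a $2^{-r}$-expander on each $\ell$-block.
\item[(b)] For every $i$, every set of $s\le N_i/\sqrt Q$ vertices of $Y_i$ spans at most $(1+1/g)s$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the Alon--Roichman argument~\cite{AR}. We use the matrix Hoeffding inequality~\cite[Theorem~1.3]{Tropp} in the following form. If $X_1,\ldots,X_\Delta$ are independent symmetric $m\times m$ matrices with mean zero and norm at most $1$, then
$$\Pr\Big[\Big\|\frac1\Delta\sum_aX_a\Big\|\ge\lambda\Big]\le2m\,e^{-\lambda^2\Delta/8}\;.$$
All $\ell$-blocks carry the same graph, so consider one of them. Let $P_a$ be the permutation matrix of $\sigma_{\ell,a}$ on this block, and let $\Pi$ be the orthogonal projection onto the constant functions. The image of any vertex under $\sigma_{\ell,a}$ is uniform in the block, so $\E[P_a]=\Pi$. Apply the inequality to $X_a=(P_a+P_a^{\top})/2-\Pi$ with $\lambda=2^{-r}$. As $\lambda^2\Delta=4^r\ge\log^2k$, part (a) fails with probability at most $2rk\,e^{-\log^2k/8}=o(1)$.

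For part (b), fix $i$ and write $N=N_i$. The graph $Y_i$ is defined by $M\le r\Delta$ permutations. Given $s$, put $j=\lfloor s/g\rfloor+1$ and $m=s+j$, so that $s<m\le(g+1)j$. If a set $S$ of size $s$ violates (b), then there are $m$ pairs $(u,\sigma)$, with $u\in S$ and $\sigma$ one of the $M$ permutations, such that $\sigma(u)\in S$. For given $S$ and given pairs, this has probability at most $(s/N)^m$. So the probability that some set of size $s$ violates (b) is at most
$$\binom Ns\binom{sM}{m}\Big(\frac sN\Big)^m\le\Big(\frac{3N}{s}\Big)^s(3M)^m\Big(\frac sN\Big)^m\le\Big((9M)^{g+1}\,\frac sN\Big)^j\le Q^{-j/4}\;.$$
The last step uses $s/N\le Q^{-1/2}$ and $(9M)^{g+1}\le2^{5r(g+1)}\le Q^{1/4}$. Each $j\ge1$ arises from at most $g$ values of $s$. Summing over $s$ and $i$, part (b) fails with probability at most $2rgQ^{-1/4}=o(1)$.
\end{proof}

From now on we fix permutations satisfying (a) and (b).

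\begin{claim}\label{claim:diam}
For $1\le i\le r$, every $(i-1)$-block has diameter at most $gw_i$.
\end{claim}
\begin{proof}
For each $\ell$, the walk along $E_\ell$ induces a walk on the $\ell$-th coordinate. Let $A$ be its transition matrix. By (a), applied to functions of this coordinate alone, $A$ has norm at most $2^{-r}$ on functions of mean zero. For $t=50rg$, every entry of $A^t$ is therefore at least $1/N_\ell-2^{-rt}=1/N_\ell-Q^{-2r}>0$. So $t$ edges of $E_\ell$ suffice to give the $\ell$-th coordinate any prescribed value, and they leave the later coordinates unchanged.

The claim is trivial for $i=1$. For $i\ge2$, correcting the coordinates $i-1,\ldots,1$ in this order joins any two vertices of an $(i-1)$-block by a path of length at most
$$50rg(w_{i-1}+\cdots+w_1)\le100rgw_{i-1}=gw_i\;.\qedhere$$
\end{proof}

\subsection{Cutting sparse graphs}

A \emph{pseudoforest} is a graph with at most one cycle in each component. Loops and pairs of parallel edges count as cycles. Call a set of edges \emph{assignable} if one can choose an end (the tail or the head) of each of them so that no vertex is chosen twice. An assignable set forms a pseudoforest, since none of its components has more edges than vertices.

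\begin{lemma}\label{lemma:assign}
Let $J$ be a graph in which every $s$ vertices span at most $(1+1/g)s$ edges, for every $s$. Then there is a random assignable set of edges that misses each edge of $J$ with probability $1/(g+1)$.
\end{lemma}
\begin{proof}
Take $g$ copies of each edge and $g+1$ copies of each vertex. By the assumption and Hall's theorem, the copies of the edges can be matched to distinct copies of their ends. Identifying the copies again gives a bipartite multigraph between $E(J)$ and $V(J)$. In it, the elements of $E(J)$ have degree $g$ and the elements of $V(J)$ have degree at most $g+1$. By K\H{o}nig's theorem it splits into $g+1$ matchings. The edges of $J$ covered by one matching form an assignable set, and each edge of $J$ is missed by exactly one matching. Choose one of the matchings uniformly at random.
\end{proof}

Pseudoforests can be cut at any scale with a constant loss. This is standard, and we include a proof in Section~\ref{sec:missing}.

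\begin{lemma}\label{lemma:chop}
Let $R>0$. In a pseudoforest with positive edge lengths, one can delete a random set of edges so that an edge of length $w$ is deleted with probability at most $2w/R$, and any two vertices in the same remaining component are joined by a path of length at most $3R$.
\end{lemma}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Item (i) follows from Lemma~\ref{lemma:random}(a) and the fact that each $\sigma_{\ell,a}$ maps $(\ell-1)$-blocks onto $(\ell-1)$-blocks.

For item (ii), a path of length at most $2gw_r$ has at most $2g$ edges from $E_r$, and no other edge changes the last coordinate. So the last coordinate takes at most $(2\Delta+1)^{2g}\le2^{10rg}\le N_r/4$ values on a ball of this radius.

It remains to prove item (iii). Let $G_i$ be the graph on $[N_i]\times\cdots\times[N_r]$ defined by the action of the permutations $\sigma_{\ell,a}$ with $\ell\ge i$, with the same labels and lengths as in $G$. Let $H'$ be the image of $H$ in $G_i$, obtained by forgetting the first $i-1$ coordinates. The two ends of an edge in $E_1\cup\cdots\cup E_{i-1}$ have the same image, and we omit these edges from $H'$. Let $J$ be the image of $H'$ in $Y_i$, obtained by keeping only the $i$-th coordinate.

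The graph $J$ has at most $N_i/\sqrt Q$ vertices. By Lemma~\ref{lemma:random}(b) we may apply Lemma~\ref{lemma:assign} to it, which gives a random assignable set $A\subseteq E(J)$. Let $A'$ be the set of edges of $H'$ whose image lies in $A$.

We claim that $A'$ is assignable. For $e\in A'$, choose its tail or its head according to the choice made for its image. Suppose that two edges of $A'$ choose the same vertex. Then their images choose the same vertex of $J$, so the images coincide. The two edges thus have the same label, and they have a common tail or a common head. Since each label acts as a permutation, the two edges are equal.

Now apply Lemma~\ref{lemma:chop}, with $R=gw_i$, to the pseudoforest $(V(H'),A')$. Put two vertices of $H$ in the same part if their images lie in the same remaining component. Edges of length less than $w_i$ are never cut. An edge of length $w\ge w_i$ is cut with probability at most
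$$\frac1{g+1}+\frac{2w}{gw_i}\le\frac{3w}{gw_i}\;.$$

Finally, let $x$ and $y$ lie in the same part. Their images are joined in $G_i$ by a path of length at most $3gw_i$. Start at $x$ and follow the labels and directions of this path in $G$. We arrive at a vertex that agrees with $y$ in the coordinates $i,\ldots,r$, that is, at a vertex in the $(i-1)$-block of $y$. By Claim~\ref{claim:diam}, $d(x,y)\le4gw_i$.
\end{proof}

\section{Proof of Theorem~\ref{theo:collapse}}\label{sec:collapse}

At each level, $F$ collapses only part of each block. Since there are $r$ levels, we cannot afford to multiply the size of the exceptional set by a constant at every step. The following lemma, proved in Section~\ref{sec:missing}, makes the loss additive. The \emph{density} of a set of vertices is the fraction of the vertices that it contains.

\begin{lemma}\label{lemma:core}
Let $\Phi$ be a regular $\lambda$-expander in which a $b$-fraction of the edges are marked as stretched, and let $W\subseteq V(\Phi)$ have density $p$. Suppose that we are given a random partition of $W$ with the following property: any two vertices of $W$ that are joined to a common vertex by unstretched edges are separated with probability at most $1/10$.

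Then there is a set $P$, either empty or a part in some outcome of the partition, such that the vertices joined to $P$ by an unstretched edge have density at least $p-10(b+2\lambda)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{theo:collapse}]
Put $\lambda=2^{-r}$ and $R_\ell=5gw_\ell/K$. We construct sets $W_1,\ldots,W_r\subseteq V$, not necessarily nested, such that
\begin{equation}\label{eq:density}
\frac{|W_\ell|}{n}\ge1-10\sum_{j=1}^{\ell}(b_j+2\lambda)\;,
\end{equation}
and such that $F(W_\ell\cap B)$ has diameter at most $R_\ell$ for every $\ell$-block $B$.

To construct $W_1$, apply Lemma~\ref{lemma:core} to each $1$-block with its edges from $E_1$. Take $W$ to be the whole block, partitioned according to the value of $F$. The ends of an unstretched edge of $E_1$ have the same image, so the hypothesis of the lemma holds. For the same reason, $F$ is constant on the set of vertices joined to $P$ by an unstretched edge. Let $W_1$ be the union of these sets over all $1$-blocks. Averaging over the blocks gives~(\ref{eq:density}).

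Suppose now that $W_i$ has been constructed, where $1\le i<r$. Fix an $(i+1)$-block $\Phi$ with its edges from $E_{i+1}$, and put $W=W_i\cap\Phi$. For each $i$-block $B\subseteq\Phi$ that meets $W$, choose a point $z_B\in F(W\cap B)$. For $y\in W\cap B$ write $z(y)=z_B$, so that $d(F(y),z(y))\le R_i$.

Call two $i$-blocks $B,B'\subseteq\Phi$ \emph{linked} if some $y\in W\cap B$ and $y'\in W\cap B'$ are joined to a common vertex by unstretched edges of $E_{i+1}$. For linked blocks,
\begin{equation}\label{eq:linked}
d(z_B,z_{B'})\le2R_i+2\tau w_{i+1}=\Big(\frac{10}K+\frac1{50}\Big)gw_i\le\frac{gw_i}{30}\;.
\end{equation}
Let $H$ be the subgraph of $G$ consisting of all the points $z_B$, together with one shortest path from $z_B$ to $z_{B'}$ for each linked pair.

We next check that $H$ is small. The block $\Phi$ consists of $N_{i+1}$ $i$-blocks. By item (i) of Theorem~\ref{theo:main}, there are at most $4\Delta^2N_{i+1}$ linked pairs. All edges have length at least $1$, so by~(\ref{eq:linked}) each of the chosen paths has at most $gK^r$ vertices. Therefore
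$$|V(H)|\le N_{i+1}(1+4\Delta^2gK^r)\le N_{i+1}\sqrt Q=N_i/\sqrt Q\;.$$
Here we used that $1+4\Delta^2gK^r=2^{O(r\log r)}$, while $\sqrt Q\ge2^{12r^2}$.

Item (iii) of Theorem~\ref{theo:main} now gives a random partition of $V(H)$ into parts of diameter at most $4gw_i$. By~(\ref{eq:linked}) and the union bound along the chosen path, it separates the points $z_B,z_{B'}$ of a linked pair with probability at most $3/30$. Partition $W$ according to the part that contains $z(y)$. This random partition satisfies the hypothesis of Lemma~\ref{lemma:core}. Let $P$ be the set given by that lemma, and let $W_{i+1}\cap\Phi$ be the set of vertices joined to $P$ by an unstretched edge of $E_{i+1}$.

If $x,x'$ are two such vertices, with corresponding neighbors $y,y'\in P$, then
$$d(F(x),F(x'))\le2\tau w_{i+1}+2R_i+d(z(y),z(y'))\le\frac{gw_i}{30}+4gw_i\le R_{i+1}\;.$$
The density bound in Lemma~\ref{lemma:core} is affine in $p$ and $b$. Averaging it over all $(i+1)$-blocks gives~(\ref{eq:density}) for $\ell=i+1$, which completes the induction.

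By~(\ref{eq:density}), the density of $W_r$ is at least $1-1/4-20r2^{-r}\ge1/2$. Since $V$ is an $r$-block, $F(W_r)$ has diameter at most $R_r\le gw_r$. This proves the first assertion. For the second, fix $z\in F(W_r)$. By item (ii) of Theorem~\ref{theo:main}, at least $n/4$ vertices $x\in W_r$ satisfy $d(x,z)>2gw_r$, and for each of them $d(x,F(x))>gw_r$.
\end{proof}

\section{Missing Proofs}\label{sec:missing}

\subsection{Proof of Lemma~\ref{lemma:chop}}

\begin{proof}
We treat each component separately. If it has a cycle of length more than $R$, delete one edge of this cycle, chosen with probability proportional to its length. An edge of length $w$ is deleted in this step with probability at most $w/R$.

The component now consists of trees hanging from a \emph{root}, which is either a single vertex or a cycle of length at most $R$. Let $h(v)$ be the distance from $v$ to the root within the component. Choose $\theta$ uniformly in $[0,R)$. Delete the edge between a vertex $v$ and its parent $u$ if the interval $(h(u),h(v)]$ meets $\theta+R\mathbb Z$. For an edge of length $w$, this happens with probability at most $w/R$.

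Each remaining component either contains the root or has a unique vertex closest to the root. From any vertex of the component, the path towards the root reaches the root or this closest vertex after length less than $R$. So any two vertices of the component are joined by a path of length at most $R+R+R$.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma:core}}

\begin{proof}
Put $\beta=b+2\lambda$. If $p\le10\beta$ we take $P=\emptyset$, so assume that $p>10\beta$. Regard each edge as two opposite arcs, and write $\mu$ for density. For $A\subseteq V(\Phi)$, let $f_A(x)$ be the fraction of the arcs leaving $x$ that end in $A$. By the expansion of $\Phi$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:mixing}
\E_x|f_A(x)-\mu(A)|\le\lambda\;,
\end{equation}
where $x$ is a uniformly random vertex.

For every vertex $x$ that has an unstretched arc into $W$, fix the end $\nu(x)$ of one such arc. Call an unstretched arc from $x$ to $y\in W$ \emph{broken} if the partition separates $y$ from $\nu(x)$. A $p$-fraction of all arcs end in $W$, so the expected fraction of broken arcs is at most $p/10$. Fix an outcome in which this fraction is at most $p/10$.

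Let $A$ and $B$ be disjoint unions of parts. For every $x$, either all the arcs from $x$ to $A$, or all the arcs from $x$ to $B$, are stretched or broken. This is because $\nu(x)$, if it is defined, lies outside one of the two sets. Together with~(\ref{eq:mixing}), this gives
$$\min\{\mu(A),\mu(B)\}\le\E_x\min\{f_A(x),f_B(x)\}+2\lambda\le b+\frac p{10}+2\lambda<\frac p5\;.$$
Suppose that every part had density at most $p/2$. Then some union of parts $A$ would have density in $[p/4,p/2]$: take a single part if one is that large, and otherwise add parts until the density first reaches $p/4$. Taking $B=W\setminus A$ would contradict the last inequality. Hence some part $P$ has $\mu(P)>p/2$.

Let $Z$ be the set of vertices with no unstretched arc into $P$. All the arcs from $Z$ to $P$ are stretched, so by~(\ref{eq:mixing}),
$$\mu(Z)\mu(P)\le\E_x[\mathbf 1_Z(x)f_P(x)]+\lambda\le\beta\;.$$
Thus $\mu(Z)\le2\beta/p$. If $p\ge1/2$, then $1-\mu(Z)\ge1-4\beta\ge p-10\beta$. If $p<1/2$, then $1-\mu(Z)\ge4/5>p$. In both cases $P$ is as required.
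\end{proof}

\section{Concluding Remarks and Open Problems}\label{sec:conc}

\begin{itemize}
\item Is $\gap(k)=\Theta(\log k/\log\log k)$? Our proof loses five factors of $r$. One arises because the $r$ coordinates share the $\log k$ available bits, and it corresponds to the saving in Theorem~\ref{theo:FHRT}. The other four come from the shrinking of the levels, from $\log\Delta$, from the ratio $K$ between consecutive lengths, and from the sum over the levels in~(\ref{eq:volume}). We have not tried to optimize them.

\item Our argument uses in an essential way that each vertex is sent to a single terminal. If vertices may be sent to distributions over terminals, then a block can be collapsed to the uniform distribution on its terminals, and the permutations $\sigma_{\ell,a}$ transport these distributions to one another. So we obtain no new lower bound for Lipschitz extension into Banach spaces, where the worst-case loss lies between $\Omega(\sqrt{\log k})$~\cite{NR} and $O(\log k/\log\log k)$~\cite{LN}. Nor do we obtain one for flow sparsifiers that are not based on contractions, or for the hardness of approximating $0$-Extension~\cite{KKMR}.

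\item A similar gap is open for Steiner Point Removal, where one seeks a minor on the terminals that approximately preserves their distances. The best possible distortion is $O(\log k)$~\cite{Filtser}, and it was recently shown to be $\Omega(\sqrt{\log k})$~\cite{CCCZ}. Distances in a minor may be realized by paths that avoid the stretched edges, so Theorem~\ref{theo:collapse} does not apply. It would be interesting to know whether several levels help for this problem too.
\end{itemize}

\end{document}
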